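\documentclass[10pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{itheorem}{Theorem}
\numberwithin{itheorem}{section}
\newtheorem{icorollary}[itheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\kk}{\Bbbk}
\newcommand{\mf}{\mathfrak}
\newcommand{\del}{\partial}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ww}{\mathbf w}
\newcommand{\Vir}{V\!ir}
\DeclareMathOperator{\Ua}{U}
\DeclareMathOperator{\Sa}{S}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frac}{Frac}
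\DeclareMathOperator{\hgt}{ht}

\title[Noetherian central quotients]{Noetherian central quotients of the enveloping algebra of an infinite-dimensional Lie superalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mf f$ be the Lie superalgebra generated by one even and one odd element, subject to the condition that brackets of odd elements are central. Like the Virasoro algebra, $\mf f$ is an infinite-dimensional central extension of linear growth. We determine which central characters give simple quotients of $\Ua(\mf f)$ and which give noetherian ones. In contrast with the Virasoro case, noetherian central quotients are plentiful: every countable commutative noetherian algebra over a field of characteristic not $2$ has a faithfully flat extension which is the centre of one.

As an application we obtain, over every countable field of characteristic $0$, a two-generator simple principal ideal domain which has intermediate growth, is not finitely presented, fails the Nullstellensatz, and does not stay noetherian under extension of the base field. We also obtain a two-generator simple noetherian domain of infinite Krull dimension.
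\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mf g$ be a finite-dimensional Lie algebra over a field $\kk$ of characteristic $0$. The enveloping algebra $\Ua(\mf g)$ and its quotients are the model examples of finitely generated noetherian algebras. They are finitely presented, have polynomial growth and finite Krull dimension, and stay noetherian when $\kk$ is extended. They also satisfy the {\em Nullstellensatz}, by which we mean that every endomorphism of a simple module is algebraic over $\kk$; see \cite{MR}. It is an old problem to decide how much of this behaviour is forced by finite generation and the noetherian condition alone.

Infinite-dimensional Lie algebras are a natural source of test cases. Let $W=\kk[t,t^{-1}]\del_t$ be the Witt algebra and let $\Vir=W\oplus\kk z$ be the Virasoro algebra. The central quotients $\Ua(\Vir)/(z-\zeta)$ are finitely generated domains of {\em intermediate growth}: faster than polynomial and slower than exponential. They have very few two-sided ideals. Petukhov and Sierra \cite{PS} showed that nontrivial Poisson primitive ideals of $\Sa(W)$ come only from {\em local functions}, which amount to linearly recurrent sequences, and that $\Sa(\Vir)/(z-\zeta)$ is Poisson simple for $\zeta\ne0$. Their conjecture that $\Ua(\Vir)/(z-\zeta)$ is then simple was recently proved by Pham and Tan \cite{PT}.

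One-sided ideals are another matter. Answering a question of Dean and Small \cite{DS}, Sierra and Walton \cite{SW} proved that $\Ua(W)$ is not noetherian, and neither is any $\Ua(\Vir)/(z-\zeta)$. They conjectured that $\Ua(\mf g)$ is never noetherian when $\dim\mf g=\infty$; see \cite{Ma} for recent progress. With these candidates ruled out, the following questions remain.
\begin{itemize}
\item Let $\mf g$ be a Lie algebra or superalgebra whose centre has infinite codimension. Can a nonzero central quotient of $\Ua(\mf g)$ be noetherian?
\item Can a finitely generated noetherian algebra have intermediate growth?
\item Is a finitely generated noetherian algebra finitely presented? Does it stay noetherian under extension of the base field?
\item Does a finitely generated noetherian algebra satisfy the Nullstellensatz? Does it have finite Krull dimension?
\end{itemize}
For background see \cite{SZ}, \cite{RS}, \cite{Ir1} and \cite[Appendix]{GW}. Over an imperfect field of characteristic $p$, an example of Resco and Small \cite{RS} deals with the first three items. As far as we know, all of the questions have been open in characteristic $0$. We answer them all, the first with a superalgebra.

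Our examples come from one Lie superalgebra $\mf f$. Its even part has basis $\del,z_0,z_1,\dots$ and its odd part has basis $\psi_0,\psi_1,\dots$. The $z_n$ are central, and
\[
[\del,\psi_n]=\psi_{n+1},\qquad
[\psi_m,\psi_n]=\begin{cases}2(-1)^{(m-n)/2}z_{(m+n)/2}& m+n\text{ even,}\\ 0& m+n\text{ odd.}\end{cases}
\]
These are the brackets of a free fermion: integration by parts gives the same pattern for the residues of the products $\phi^{(m)}\phi^{(n)}$ of derivatives of a Laurent polynomial $\phi$. Let $Z=\kk[z_0,z_1,\dots]\subset\Ua(\mf f)$. Given a homomorphism $\chi$ from $Z$ to a commutative algebra $R$, put
\[ \Ua_\chi=\Ua(\mf f)\otimes_ZR.\]
If $\chi$ is onto we call $\Ua_\chi$ a {\em central quotient}; it is then generated by $\del$ and $\psi_0$.

Suppose first that $R$ is a field. By analogy with \cite[Remark~3.1.2]{PS}, we call $\chi$ {\em local} if the sequence $\chi(z_0),\chi(z_1),\dots$ is linearly recurrent. Two-sided ideals then obey the dichotomy familiar from \cite{PS}. The new feature is that one-sided ideals are controlled by the arithmetic of a quadratic form.

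\begin{itheorem}[Theorem~\ref{Tfield}]\label{iTfield}
Let $\chi:Z\to K$, where $K$ is a field, and let $\Cl_\chi\subset\Ua_\chi$ be the Clifford algebra generated over $K$ by the $\psi_n$.
\begin{enumerate}
\item[$(1)$] $\Ua_\chi$ is simple if and only if $\chi$ is not local.
\item[$(2)$] $\Ua_\chi$ is noetherian if and only if $\Cl_\chi$ is a matrix ring over a division ring.
\item[$(3)$] If $K=K_0(\alpha_0,\alpha_1,\dots)$ is purely transcendental and $\chi(z_n)=\alpha_n$, then $\Ua_\chi$ is a simple principal ideal domain.
\end{enumerate}
\end{itheorem}

The character in $(3)$ is the counterpart of the non-local function $\varkappa$ of \cite[Remark~3.0.3]{PS}. Taking $\kk=K$ gives a noetherian central quotient, but over a rather special field. Our main theorem works over any countable field, and lets us build an arbitrary countable commutative noetherian algebra into the centre. Below, $C(\ww)$ is the polynomial ring over $C$ in countably many variables, localised at the polynomials whose coefficients generate the unit ideal.

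\begin{itheorem}[Theorem~\ref{Tmain}]\label{iTmain}
Let $\kk$ be a countable field of characteristic not $2$, and let $C\neq0$ be a countable commutative noetherian $\kk$-algebra. Then $\Ua(\mf f)$ has a left and right noetherian central quotient $A$ with centre $C(\ww)$. The ring $A$ is generated by two elements, and its ideals correspond bijectively to those of its centre. If $C$ is a domain then so is $A$.
\end{itheorem}

The case $C=\kk$ already gives:

\begin{icorollary}[Corollary~\ref{Cpid}]
Over every countable field $\kk$ of characteristic not $2$, for instance $\QQ$ or $\overline\QQ$, there is a two-generator simple principal ideal domain $A$ such that:
\begin{enumerate}
\item[$(1)$] $A$ has growth $\exp(\sqrt n)$;
\item[$(2)$] $A$ is not finitely presented;
\item[$(3)$] $A\otimes_\kk A$ is not noetherian, and nor is $A\otimes_\kk\Omega$ for some field $\Omega\supset\kk$;
\item[$(4)$] every simple $A$-module has an endomorphism which is transcendental over $\kk$.
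\end{enumerate}
\end{icorollary}

Varying $C$, we find continuum many finitely generated noetherian rings (Corollary~\ref{Cmany}). Finally, a small change in the construction shrinks the centre to $\kk$ while keeping $C$ as a subring.

\begin{itheorem}[Theorem~\ref{Tcentral}]
Over every countable field $\kk$ of characteristic $0$ there is a two-generator simple noetherian domain with centre $\kk$, intermediate growth, and infinite Krull dimension.
\end{itheorem}

The closest earlier work is that of Resco and Small. Their algebra is $E[\del;\delta]$, where $E=\mathbb F_p(t_0,t_1,\dots)$ and $\delta(t_n)=t_{n+1}$; it is finitely generated over $E^p$. We take from them the idea of adjoining a shift derivation to a locally finite-dimensional division algebra. In characteristic $0$ an algebraic field extension has no derivations over the base, so we use instead an infinite tensor product of quaternion algebras, a kind of division ring that goes back to K\"othe \cite{Ko}. The purely even analogue of $\mf f$ modulo its centre is Smith's example \cite{Sm} of a Lie algebra whose enveloping algebra has intermediate growth. The idea of storing countably much information in the centre of a finitely generated object is due to Hall \cite{Ha}, and Irving \cite{Ir2} constructed finitely generated simple Ore domains with large centres. The work in Theorem~\ref{iTmain} lies in doing this while retaining the noetherian property.

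We close the introduction with the limits of our results. They do not decide the Sierra--Walton conjecture: $\mf f$ is a superalgebra, and $\Ua(\mf f)$ itself is not noetherian. Our examples are not connected graded, and the method gives none over $\mathbb C$. We return to this in Subsection~\ref{SSquestions}.

\section{Central quotients and Clifford algebras}

In this section we present the algebras $\Ua_\chi$ as differential operator rings over Clifford algebras, and show that the Clifford algebra can be prescribed almost freely.

Throughout, $\kk$ is a field of characteristic not $2$ and $R$ is a commutative $\kk$-algebra. {\em Noetherian} and {\em principal} mean on both sides. For a prime $P$ of $R$ we write $\kappa(P)=\Frac(R/P)$. If $\delta$ is a derivation of a ring $\Lambda$, then $\Lambda[\del;\delta]$ is the Ore extension with $\del a-a\del=\delta(a)$. It is free over $\Lambda$ on either side, with basis the powers of $\del$. By \cite[Theorem~1.2.9]{MR}, it is a domain if $\Lambda$ is, noetherian if $\Lambda$ is, and a principal ideal domain if $\Lambda$ is a division ring. Conversely, if $\Lambda[\del;\delta]$ is noetherian then so is $\Lambda$, by freeness.

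\subsection{The algebras $\Ua_\chi$}\label{SSbasic}

Let $V$ be a free $R$-module with basis $v_0,v_1,\dots$ and a symmetric bilinear form $B$. The {\em Clifford algebra} $\Cl(V)$ is generated over $R$ by $V$, with relations $vw+wv=2B(v,w)$. For a finite set $S=\{i_1<\dots<i_k\}$ put $v_S=v_{i_1}\cdots v_{i_k}$. The $v_S$ form an $R$-basis of $\Cl(V)$ \cite[Chapter~IV, \S1]{Kn}. There is an anti-automorphism of $\Cl(V)$ fixing $V$, so $\Cl(V)$ is left noetherian if and only if it is right noetherian.

Given $\chi:Z\to R$, let $V_\chi=\bigoplus_nR\psi_n$, with the form
\begin{equation}\label{Eform}
B(\psi_m,\psi_n)=\begin{cases}(-1)^{(m-n)/2}\chi(z_{(m+n)/2})& m+n\text{ even,}\\ 0& m+n\text{ odd.}\end{cases}
\end{equation}
The $R$-linear map $\delta:\psi_n\mapsto\psi_{n+1}$ satisfies $B(\delta v,w)+B(v,\delta w)=0$, so it extends to a derivation of $\Cl_\chi:=\Cl(V_\chi)$. (For $\chi=\mathrm{id}_Z$, the same equation is the only nontrivial case of the Jacobi identity for $\mf f$.) Comparing generators and relations, we have
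\[ \Ua_\chi=\Cl_\chi[\del;\delta].\]
Thus the elements $\psi_S\del^k$ form an $R$-basis of $\Ua_\chi$. Note that $\psi_n^2=\chi(z_n)$.

\begin{lemma}\label{Lgrowth}
Let $\Ua_\chi$ be a nonzero central quotient, and let $\gamma(n)$ be the dimension of the $\kk$-span of the words of length at most $n$ in $\del$ and $\psi_0$. Then
\[ 2^{\lfloor\sqrt n\rfloor}\le\gamma(n)\le(n+1)^2e^{\pi\sqrt{2n/3}}.\]
\end{lemma}
\begin{proof}
Grade $\Ua(\mf f)$ by $\deg\del=1$, $\deg\psi_n=n+1$ and $\deg z_n=2n+2$. It is generated in degree $1$, and its Hilbert series is
\[ \frac1{1-q}\prod_{n\ge1}\frac{1+q^n}{1-q^{2n}}=\frac1{1-q}\prod_{n\ge1}\frac1{1-q^n}.\]
Hence $\gamma(n)\le(n+1)^2p(n)$, where $p(n)\le e^{\pi\sqrt{2n/3}}$ is the partition function. On the other hand, the $\psi_S$ with $S\subseteq\{0,\dots,\lfloor\sqrt n\rfloor-1\}$ have degree at most $n$ and are linearly independent in $\Ua_\chi$.
\end{proof}

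\subsection{Prescribing the Clifford algebra}\label{SSdiag}

Given units $d_0,d_1,\dots\in R^\times$, let $\langle d_0,d_1,\dots\rangle$ be the free $R$-module with an orthogonal basis $e_0,e_1,\dots$ such that $B(e_n,e_n)=d_n$. We call a form {\em diagonalisable} if it is isometric to one of these. In the Clifford algebra each $e_S$ is a unit, and
\begin{equation}\label{Esign}
e_Se_T=(-1)^{|S||T|-|S\cap T|}e_Te_S.
\end{equation}
Put $D_n=d_0d_1\cdots d_n$ and $D_{-1}=1$.

Every diagonalisable form is some $V_\chi$. This is the classical passage from a three-term recurrence to a moment sequence. For use in Subsection~\ref{SScentral} we allow a derivation of $R$ as well.

\begin{lemma}\label{Ljacobi}
Let $V=\langle d_0,d_1,\dots\rangle$ and let $\eta$ be a $\kk$-linear derivation of $R$. Then $\eta$ extends to a derivation $\delta$ of $\Cl(V)$ with the following properties.
\begin{itemize}
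\item[(a)] The elements $\psi_n:=\delta^n(e_0)$ form a basis of $V$, and $\det\bigl(B(\psi_i,\psi_j)\bigr)_{0\le i,j\le n}=D_n$.
\item[(b)] If $\eta=0$ then $\Cl(V)[\del;\delta]=\Ua_\chi$, where $\chi(z_n)=B(\psi_n,\psi_n)$. Moreover, each $D_n$ is a polynomial with integer coefficients in the $\chi(z_i)$.
\end{itemize}
\end{lemma}
\begin{proof}
Define $\delta:V\to V$ by $\delta(re_n)=\eta(r)e_n+r\delta(e_n)$ and
\[ \delta(e_n)=e_{n+1}+\frac{\eta(d_n)}{2d_n}\,e_n-\frac{d_n}{d_{n-1}}\,e_{n-1},\]
omitting the last term if $n=0$. Then
\begin{equation}\label{Ecompatible}
B(\delta v,w)+B(v,\delta w)=\eta(B(v,w)).
\end{equation}
Indeed, it suffices to check this on basis vectors. The left side is $\eta(d_n)$ for $(e_n,e_n)$, is $d_{n+1}-d_{n+1}=0$ for $(e_n,e_{n+1})$, and vanishes when the indices differ by more than $1$. Now $\eta$ and $\delta$ define a derivation of the tensor algebra of $V$ over $R$, which by \eqref{Ecompatible} descends to $\Cl(V)$.

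By induction $\psi_n\in e_n+\sum_{m<n}Re_m$, which gives (a). If $\eta=0$, then \eqref{Ecompatible} gives $B(\psi_{m+1},\psi_n)=-B(\psi_m,\psi_{n+1})$, and in particular $B(\psi_n,\psi_{n+1})=0$. These relations imply \eqref{Eform}, and (b) follows.
\end{proof}

For $a,b\in R^\times$, let $(a,b)_R$ be the quaternion algebra with generators $x,y$ and relations $x^2=a$, $y^2=b$, $xy=-yx$.

\begin{lemma}\label{Lquat}
Let $a_m,b_m\in R^\times$ for $m\ge0$. There are $d_0,d_1,\ldots\in R^\times$ such that $D_{2m}=(-1)^ma_m$ for all $m$ and
\[ \Cl\langle d_0,d_1,\dots\rangle\cong\bigotimes_{m\ge0}(a_m,b_m)_R.\]
\end{lemma}
\begin{proof}
Set $D_{2m}=(-1)^ma_m$, $D_{2m+1}=-b_mD_{2m-1}$ and $d_n=D_n/D_{n-1}$. Let
\[ x_m=e_0e_1\cdots e_{2m},\qquad y_m=e_{2m}e_{2m+1}.\]
Then $x_m^2=(-1)^mD_{2m}=a_m$ and $y_m^2=-d_{2m}d_{2m+1}=b_m$. By \eqref{Esign}, $x_m$ anticommutes with $y_m$, and both commute with $x_l$ and $y_l$ for $l\ne m$. Since $x_m=y_0\cdots y_{m-1}e_{2m}$, the $x_m,y_m$ with $m<n$ generate the same $R$-algebra as $e_0,\dots,e_{2n-1}$. We obtain a surjection from $\bigotimes_{m<n}(a_m,b_m)_R$ onto this algebra. Both are free of rank $4^n$, so it is an isomorphism. Now take the union over $n$.
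\end{proof}

\section{Ideals and local characters}

We now find the two-sided ideals of $\Ua_\chi$ when $V_\chi$ is diagonalisable, and use this to prove Theorem~\ref{iTfield}.

\subsection{Two-sided ideals}

\begin{proposition}\label{Pideals}
Let $V$ be a diagonalisable form over $R$ and let $\Lambda=\Cl(V)$. Let $\psi_0,\psi_1,\dots$ be a basis of $V$, and let $\delta$ be a derivation of $\Lambda$, not necessarily $R$-linear, with $\delta(\psi_n)=\psi_{n+1}$. Put $A=\Lambda[\del;\delta]$.
\begin{itemize}
\item[(a)] The centre of $\Lambda$ is $R$, and every nonzero ideal of $\Lambda$ meets $R$ nontrivially.
\item[(b)] An element of $A$ which commutes with every $\psi_m$ lies in $R$.
\item[(c)] Every nonzero ideal of $A$ meets $R$ nontrivially.
\end{itemize}
\end{proposition}
\begin{proof}
(a). By \eqref{Esign}, conjugation by the $e_n$ gives commuting involutions of $\Lambda$, each acting on $Re_S$ by a sign. If $S\ne T$ then some $e_n$ gives different signs on $e_S$ and $e_T$: take $n\notin S\cup T$ if $|S|$ and $|T|$ have different parity, and take $n$ in exactly one of $S,T$ otherwise. As $2$ is invertible, the centre is $Re_\emptyset=R$, and an ideal containing $\sum r_Se_S$ contains each $r_Se_S$. It therefore contains each $r_S$.

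(b). Let $h=\sum_ic_i\del^i$ commute with every $\psi_m$, where $c_i\in\Lambda$. Choose $m$ so that all $c_i$ lie in the $R$-algebra generated by $\psi_0,\dots,\psi_{m-1}$. The coefficient of $\del^0$ in $h\psi_m-\psi_mh$ is
\[ (c_0\psi_m-\psi_mc_0)+\sum_{i\ge1}c_i\psi_{m+i}.\]
The bracketed term involves only $\psi_0,\dots,\psi_m$. Expanding in the basis $\psi_S$, we see that $c_i=0$ for $i\ge1$. So $h$ is in the centre of $\Lambda$.

(c). Let $I\ne0$ be an ideal, and let $n$ be the least degree in $\del$ of a nonzero element of $I$. The coefficients of $\del^n$ in the elements of $I$ of degree at most $n$ form a nonzero ideal of $\Lambda$. By (a), some $h\in I$ of degree $n$ has leading coefficient in $R$. Each $h\psi_m-\psi_mh$ lies in $I$ and has degree less than $n$, so is zero. By (b), $h\in R$.
\end{proof}

\begin{corollary}\label{Cideals}
If $V_\chi$ is diagonalisable, then $\Ua_\chi$ has centre $R$, and $J\mapsto J\Ua_\chi$ is a bijection from ideals of $R$ to ideals of $\Ua_\chi$.
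\end{corollary}
\begin{proof}
The centre is given by Proposition~\ref{Pideals}(b), and $J\Ua_\chi\cap R=J$ by freeness. Let $I$ be an ideal of $\Ua_\chi$ and let $J=I\cap R$. Then $\Ua_\chi/J\Ua_\chi=\Ua_{\overline\chi}$, where $\overline\chi:Z\to R/J$, and $V_{\overline\chi}$ is again diagonalisable. The image of $I$ meets $R/J$ trivially, so it is zero by Proposition~\ref{Pideals}(c).
\end{proof}

\subsection{Characters with values in a field}\label{SSfield}

\begin{definition}\label{Dlocal}
Let $K\supseteq\kk$ be a field. A homomorphism $\chi:Z\to K$ is {\em local} if the sequence $(\chi(z_n))$ is linearly recurrent; equivalently, if $\sum\chi(z_n)q^n\in K[[q]]$ is a rational function.
\end{definition}

\begin{theorem}\label{Tfield}
Let $K\supseteq\kk$ be a field and let $\chi:Z\to K$.
\begin{itemize}
\item[(a)] $\Ua_\chi$ is simple if and only if $\chi$ is not local. In this case $V_\chi$ is diagonalisable.
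\item[(b)] $\Ua_\chi$ is noetherian if and only if $\Cl_\chi$ is a matrix ring over a division ring. In this case $\chi$ is not local.
\item[(c)] Suppose that the elements $\alpha_n=\chi(z_n)$ are algebraically independent over a subfield $K_0$ and that $K=K_0(\alpha_0,\alpha_1,\dots)$. Then $\Ua_\chi$ is a simple principal ideal domain with centre $K$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\mu_n=B(\psi_n,\psi_0)$. Then $B(\psi_i,\psi_n)=(-1)^n\mu_{i+n}$ and $\sum\mu_nq^n=\sum\chi(z_n)(-q^2)^n$. A vector $\sum c_i\psi_i$ lies in the radical $N$ of $B$ exactly when $\sum_ic_i\mu_{i+n}=0$ for all $n$. Hence $N\ne0$ if and only if $\chi$ is local.

Suppose that $\chi$ is local. The subspace $N$ is $\delta$-stable, and $V_\chi$ is free of rank one over $K[\delta]$, so $\dim N=\infty$. The surjection $\Ua_\chi\to\Cl(V_\chi/N)[\del;\delta]$ shows that $\Ua_\chi$ is not simple. For each subspace $N'\subseteq N$, the kernel of $\Cl_\chi\to\Cl(V_\chi/N')$ meets $V_\chi$ in $N'$. So $\Cl_\chi$ is not noetherian, and neither is $\Ua_\chi$.

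Suppose that $\chi$ is not local, so that $B$ is nondegenerate. Let $F\subset V_\chi$ be a finite-dimensional nondegenerate subspace. Then $V_\chi=F\oplus F^\perp$, and each vector of $F^\perp$ lies in a nondegenerate subspace of $F^\perp$ of dimension at most $2$. Treating the $\psi_n$ in turn, we write $V_\chi$ as an orthogonal sum of finite-dimensional nondegenerate subspaces. Thus $V_\chi$ is diagonalisable, and Corollary~\ref{Cideals} completes (a).

In this case $\Cl_\chi$ is simple by Proposition~\ref{Pideals}(a). It is also a union of finite-dimensional simple algebras, namely the Clifford algebras of nondegenerate subspaces of even dimension. Thus each finitely generated left ideal is generated by an idempotent. If $\Cl_\chi$ is noetherian, every left ideal is therefore a direct summand, and $\Cl_\chi$ is simple artinian. This proves (b).

For (c), let $G_n=\det(B(\psi_i,\psi_j))_{0\le i,j\le n}$ and $G_{-1}=1$. The last diagonal entry of this matrix is $\alpha_n$, and the other entries involve only $\alpha_0,\dots,\alpha_{n-1}$. So $G_n\in\alpha_nG_{n-1}+K_0[\alpha_0,\dots,\alpha_{n-1}]$, and by induction $G_n\ne0$. The Gram--Schmidt process gives $V_\chi=\langle d_0,d_1,\dots\rangle$ with
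\[ d_n=G_n/G_{n-1}\in\alpha_n+K_0(\alpha_0,\dots,\alpha_{n-1}).\]
Hence the $d_n$ are algebraically independent over $K_0$ and generate $K$. It follows that $\Cl_\chi$ is obtained from the skew polynomial ring over $K_0$ in anticommuting variables $e_0,e_1,\dots$ by inverting the nonzero elements of $K_0[e_0^2,e_1^2,\dots]$. So $\Cl_\chi$ is a domain. Being a union of finite-dimensional $K$-algebras, it is a division ring. Thus $\Ua_\chi$ is a principal ideal domain, and Corollary~\ref{Cideals} gives the rest.
\end{proof}

\section{Noetherian central quotients}

The goal of this section is Theorem~\ref{iTmain}. Two requirements compete here. For $\chi$ to map onto a ring such as $\kk(\ww)$, its values must satisfy infinitely many algebraic relations over $\kk$, whereas the proof of Theorem~\ref{Tfield}(c) used algebraic independence. We will impose only relations which define split conics, since these do not create zero divisors in a division algebra.

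\subsection{A fibrewise criterion}

\begin{proposition}\label{Pfibre}
Let $R$ be noetherian, let $V$ be a free $R$-module of countable rank with a symmetric bilinear form, and let $\Lambda=\Cl(V)$. If $\Lambda\otimes_R\kappa(P)$ is noetherian for every prime $P$ of $R$, then $\Lambda$ is noetherian.
\end{proposition}
\begin{proof}
Suppose not. Choose an ideal $J$ of $R$ maximal such that $\Lambda/J\Lambda$ is not left noetherian, and replace $R$ by $R/J$. Then:
\begin{equation}\label{Einduct}
\text{a finitely generated left $\Lambda$-module killed by a nonzero element of $R$ is noetherian.}
\end{equation}
If $f,g\in R$ were nonzero with $fg=0$, then $f\Lambda$ and $\Lambda/f\Lambda$ would both be noetherian. So $R$ is a domain; let $K=\Frac R$.

Let $\Lambda_n$ be the $R$-subalgebra generated by the first $n$ basis vectors of $V$. It is a finite $R$-module, and $\Lambda$ is a free right $\Lambda_n$-module, with basis the monomials in the remaining basis vectors taken in decreasing order.

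Let $I$ be a left ideal of $\Lambda$. Since $\Lambda\otimes_RK$ is noetherian, there is a finitely generated left ideal $I_0\subseteq I$ such that $I/I_0$ is $R$-torsion. The generators of $I_0$ lie in some $\Lambda_n$, so $\Lambda/I_0=\Lambda\otimes_{\Lambda_n}M$ for a cyclic $\Lambda_n$-module $M$. Let $T$ be the $R$-torsion submodule of $M$. It is a $\Lambda_n$-submodule which is finite over $R$, and so is killed by a nonzero element of $R$. By \eqref{Einduct}, $\Lambda\otimes_{\Lambda_n}T$ is noetherian. In the exact sequence
\[ 0\to\Lambda\otimes_{\Lambda_n}T\to\Lambda/I_0\to\Lambda\otimes_{\Lambda_n}(M/T)\to0,\]
the last term is, as an $R$-module, a direct sum of copies of $M/T$. It is therefore torsion-free, so $I/I_0\subseteq\Lambda\otimes_{\Lambda_n}T$. Hence $I$ is finitely generated. As $I$ was arbitrary, this is a contradiction.
\end{proof}

\subsection{The construction}\label{SSmain}

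\begin{notation}\label{Nnagata}
Let $C\ne0$ be a commutative noetherian $\kk$-algebra and let $\ww=\{s_j,t_j,u_j\mid j\ge0\}$ be variables. Let $\Sigma\subset C[\ww]$ be the set of polynomials whose coefficients generate the unit ideal. It is the complement of the union of the primes $\mf mC[\ww]$, for $\mf m$ maximal in $C$, so it is multiplicatively closed. Its elements are not zero divisors, since a zero divisor in a polynomial ring is killed by a nonzero constant. Put
\[ C(\ww)=\Sigma^{-1}C[\ww],\qquad C_j=C[s_i,t_i,u_i\mid i<j],\qquad R_j=(\Sigma\cap C_j)^{-1}C_j.\]
Thus $R_0=C$ and $C(\ww)=\bigcup_jR_j$. For each prime $\mf q$ of $C$, the ideal $\mf qC(\ww)$ is a prime lying over $\mf q$.
\end{notation}

\begin{theorem}\label{Tmain}
Let $C\ne0$ be a countable commutative noetherian $\kk$-algebra and let $R=C(\ww)$. There is a surjection $\chi:Z\to R$ such that $A=\Ua_\chi$ has the following properties.
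\begin{itemize}
\item[(a)] $A$ is noetherian, and is generated as a ring by $\del$ and $\psi_0$.
\item[(b)] The centre of $A$ is $R$, and $J\mapsto JA$ is a bijection from ideals of $R$ to ideals of $A$.
\item[(c)] If $\mf q$ is a prime of $C$, then $A/\mf qA$ is a domain and $\mf qA\cap C=\mf q$.
\item[(d)] If $C$ is a field, then $A$ is a simple principal ideal domain.
\end{itemize}
\end{theorem}

The proof needs three preliminary results. The first is due to Gilmer and Heinzer \cite{GH}; we include the short argument.

\begin{lemma}\label{Lnagata}
Let $P$ be a prime of $C(\ww)$. Then $P\cap C[\ww]$ is generated by $P\cap C_k$ for some $k$. Consequently $C(\ww)$ is noetherian.
\end{lemma}
\begin{proof}
Let $\mf p=P\cap C[\ww]$ and $\mf p_j=P\cap C_j$. Suppose that the coefficients of $f_1,\dots,f_l\in\mf p$ together generate $C$. Taking a variable $w$ which occurs in no $f_i$, we get $\sum w^if_i\in\mf p\cap\Sigma$, which is impossible. So $\mf p\subseteq\mf mC[\ww]$ for some maximal ideal $\mf m$ of $C$.

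Extending a prime of a noetherian ring to a polynomial ring in finitely many variables preserves its height. Hence $\hgt\mf p_j\le\hgt\mf m<\infty$, and $\mf p_jC_{j+1}\subseteq\mf p_{j+1}$ is a prime of height $\hgt\mf p_j$. The heights of the $\mf p_j$ are therefore eventually constant, and from then on $\mf p_{j+1}=\mf p_jC_{j+1}$. This proves the first claim. In particular all primes of $C(\ww)$ are finitely generated, so $C(\ww)$ is noetherian by Cohen's theorem.
\end{proof}

\begin{lemma}\label{Lconic}
Let $\Delta$ be a finite-dimensional division algebra over a field $F\supseteq\kk$, let $r\in F^\times$, and let $F'=F(s,t,u)$ be purely transcendental. Then
\[ \Delta\otimes_F\bigl((s,t)_{F'}\otimes_{F'}(s+r,u)_{F'}\bigr)\]
is a division algebra.
\end{lemma}
\begin{proof}
Let $\Gamma=F[x_1,x_2]/(x_2^2-x_1^2-r)$. As $(x_2+x_1)(x_2-x_1)=r\neq0$, we have $\Gamma=F[v,v^{-1}]$ with $v=x_1+x_2$. Form the iterated skew polynomial ring
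\[ H=\Gamma[y_1;\sigma_1][y_2;\sigma_2],\]
where $\sigma_i$ changes the sign of $x_i$ and fixes the other generators. The elements $s=x_1^2$, $t=y_1^2$, $u=y_2^2$ generate a central polynomial ring, over which $H$ is free on the sixteen squarefree monomials in $x_1,x_2,y_1,y_2$. Since $x_2^2=s+r$,
\[ H\otimes_{F[s,t,u]}F'=(s,t)_{F'}\otimes_{F'}(s+r,u)_{F'}.\]
So the algebra in the statement is a central localisation of
\[ \Delta\otimes_FH=\Delta[v,v^{-1}][y_1;\sigma_1][y_2;\sigma_2],\]
which is a domain. A domain which is finite-dimensional over $F'$ is a division algebra.
\end{proof}

\begin{proposition}\label{Pform}
Let $C\ne0$ be a countable commutative noetherian $\kk$-algebra and let $R=C(\ww)$. There are $d_0,d_1,\ldots\in R^\times$ such that, with $\Lambda=\Cl\langle d_0,d_1,\dots\rangle$:
\begin{itemize}
\item[(a)] the products $D_n=d_0\cdots d_n$ generate $R$ as a ring;
\item[(b)] $\Lambda$ is noetherian;
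\item[(c)] $\Lambda\otimes_R\kappa(\mf qR)$ is a division ring for every prime $\mf q$ of $C$.
\end{itemize}
\end{proposition}
\begin{proof}
We first note that $s_j+r$ is a unit of $R_{j+1}$ for every $r\in R_j$. Indeed, write $r=f/g$ with $f\in C_j$ and $g\in\Sigma\cap C_j$. The coefficients of $s_jg+f$ include those of $g$, so $s_jg+f\in\Sigma$. In particular $r=(s_j+r)-s_j$ is a difference of units, so $R^\times$ generates $R$.

The group $R^\times=\bigcup_jR_j^\times$ is countable. Listing its elements, and inserting copies of $1$ where necessary, we obtain a sequence $r_0,r_1,\dots$ which contains every unit of $R$ and has $r_j\in R_j^\times$ for all $j$. Apply Lemma~\ref{Lquat} with
\[ a_{2j}=s_j,\quad b_{2j}=t_j,\qquad a_{2j+1}=s_j+r_j,\quad b_{2j+1}=u_j.\]
The ring generated by the $D_n$ contains every $a_m$, and so contains every $r_j=a_{2j+1}-a_{2j}$. This proves (a).

Let $P$ be a prime of $R$, and choose $k$ as in Lemma~\ref{Lnagata}. Put $F_j=\Frac\bigl(C_j/(P\cap C_j)\bigr)$. Then $\kappa(P)=\bigcup_jF_j$, and for $j\ge k$ the extension $F_{j+1}=F_j(s_j,t_j,u_j)$ is purely transcendental. The map $R\to\kappa(P)$ sends $R_j$ into $F_j$, and so sends $r_j$ into $F_j^\times$. For $j\ge k$ let
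\[ \Delta_j=\bigotimes_{2k\le m<2j}(a_m,b_m)_{F_j}.\]
Then $\Delta_k=F_k$, and
\[ \Delta_{j+1}=\Delta_j\otimes_{F_j}\bigl((s_j,t_j)_{F_{j+1}}\otimes_{F_{j+1}}(s_j+r_j,u_j)_{F_{j+1}}\bigr).\]
By Lemma~\ref{Lconic} and induction, every $\Delta_j$ is a division algebra. Hence so is their union $\Delta=\bigotimes_{m\ge2k}(a_m,b_m)_{\kappa(P)}$. Now
\[ \Lambda\otimes_R\kappa(P)=\Bigl(\bigotimes_{m<2k}(a_m,b_m)_{\kappa(P)}\Bigr)\otimes_{\kappa(P)}\Delta\]
is finite-dimensional over $\Delta$ on each side, so it is noetherian. As $R$ is noetherian by Lemma~\ref{Lnagata}, Proposition~\ref{Pfibre} gives (b). If $P=\mf qR$ we may take $k=0$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Take $\Lambda$ from Proposition~\ref{Pform}. By Lemma~\ref{Ljacobi} with $\eta=0$, there is $\chi:Z\to R$ such that $A=\Ua_\chi=\Lambda[\del;\delta]$. This ring is noetherian because $\Lambda$ is. The subring generated by the $\chi(z_n)$ contains every $D_n$, so it equals $R$; in particular $\chi$ is onto. The subring generated by $\del$ and $\psi_0$ contains every $\psi_n$ and every $\psi_n^2=\chi(z_n)$, so it equals $A$. This proves (a), and (b) is Corollary~\ref{Cideals}.

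For (c), the algebra $\Lambda/\mf q\Lambda$ is free over the domain $R/\mf qR$, so it embeds in the division ring $\Lambda\otimes_R\kappa(\mf qR)$. Thus $A/\mf qA=(\Lambda/\mf q\Lambda)[\del;\delta]$ is a domain. By (b), $\mf qA\cap C=\mf qR\cap C=\mf q$. Finally, if $C$ is a field then $R$ is a field and $\Lambda$ is a division ring, which gives (d).
\end{proof}

\section{Implications for finitely generated noetherian algebras}

We now draw the consequences announced in the introduction, and end with some questions.

\subsection{Failure of finiteness conditions}

\begin{proposition}\label{Pfail}
Let $A$ be any nonzero noetherian central quotient of $\Ua(\mf f)$.
\begin{itemize}
\item[(a)] $A$ is not finitely presented as a $\kk$-algebra.
\item[(b)] $A\otimes_\kk A$ is not noetherian, and $A\otimes_\kk\Omega$ is not noetherian for some field $\Omega\supseteq\kk$.
\end{itemize}
\end{proposition}
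\begin{proof}
Write $A=\Ua(\mf f)/J\Ua(\mf f)$ and $R=Z/J$. Since $A$ is free over $R$, the ring $R$ is noetherian.

(a). The algebra $\Ua(\mf f)$ is finitely generated. So if $A$ is finitely presented, then $J\Ua(\mf f)$ is a finitely generated two-sided ideal, and equals $J_0\Ua(\mf f)$ for a finitely generated ideal $J_0\subseteq J$ of $Z$. By freeness, $J=J_0$. The generators of $J$ involve only finitely many $z_n$, so $R$ is a polynomial ring in infinitely many variables over a nonzero ring. This is not noetherian.

(b). Suppose that a $\kk$-algebra contains commuting elements $g_0,g_1,\dots$ with $g_n^2=1$ whose squarefree products are linearly independent. The idempotents $\epsilon_n=\prod_{i<n}(1+g_i)/2$ then decrease strictly, so the $1-\epsilon_n$ generate a strictly increasing chain of left ideals. It therefore suffices to find such $g_n$ in a quotient of each algebra.

Let $K$ be the quotient of $R$ by a maximal ideal, and let $\nu:Z\to K$ be the induced map. Then $\Ua_\nu$ is a quotient of $A$, so by Theorem~\ref{Tfield} we may write $V_\nu=\langle d_0,d_1,\dots\rangle$. In the quotient $\Ua_\nu\otimes_K\Ua_\nu$ of $A\otimes_\kk A$, take $g_n=d_n^{-1}e_n\otimes e_n$. For $\Omega=\overline K$, in the quotient $\Ua_\nu\otimes_K\Omega$ of $A\otimes_\kk\Omega$, take $g_n=e_{2n}e_{2n+1}/\sqrt{-d_{2n}d_{2n+1}}$.
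\end{proof}

\begin{corollary}\label{Cpid}
Let $\kk$ be countable. There is a simple principal ideal domain $A$, generated over $\kk$ by two elements, which has growth $\exp(\sqrt n)$, satisfies both conclusions of Proposition~\ref{Pfail}, and has no simple module whose endomorphism ring is algebraic over $\kk$.
\end{corollary}
\begin{proof}
Take $C=\kk$ in Theorem~\ref{Tmain}, and apply Lemma~\ref{Lgrowth} and Proposition~\ref{Pfail}. The centre of $A$ is the field $\kk(\ww)$, which embeds in the endomorphism ring of every nonzero module.
\end{proof}

\begin{remark}
If $\kk=K_0(\alpha_0,\alpha_1,\dots)$ is purely transcendental, with $K_0$ of any cardinality, then Theorem~\ref{Tfield}(c) gives a central quotient with centre $\kk$. It has all the properties in Corollary~\ref{Cpid} except possibly the last.
\end{remark}

There are only countably many finitely generated commutative rings up to isomorphism, by the Hilbert basis theorem. The noetherian condition alone does not have this effect.

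\begin{corollary}\label{Cmany}
There are continuum many pairwise non-isomorphic simple principal ideal domains of characteristic $0$ which are generated as rings by two elements.
\end{corollary}
\begin{proof}
For a set $\Pi$ of prime numbers, apply Theorem~\ref{Tmain} to $\kk=\QQ$ and $C=\QQ(\sqrt p\mid p\in\Pi)$. Then $\Pi$ is the set of primes which are squares in the centre $C(\ww)$ of $A$.
\end{proof}

\subsection{Central simple examples and Krull dimension}\label{SScentral}

We recall Nagata's example \cite[Appendix~A1, Example~1]{Na}. Let $X$ be a disjoint union of finite sets of variables $X_1,X_2,\dots$ with $|X_k|=k$. The localisation of $\kk[X]$ at the complement of the union of the primes $(X_k)$ is a noetherian domain of infinite Krull dimension. It is countable if $\kk$ is. For this choice of $C$, Theorem~\ref{Tmain}(c) gives a finitely generated noetherian domain with chains of completely prime ideals of every finite length. Letting $\del$ act nontrivially on $R$ gives simple examples as well. The use of a derivation to make a ring of large Krull dimension simple is standard; compare \cite{GW2}.

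\begin{theorem}\label{Tcentral}
Let $\kk$ be a countable field of characteristic $0$. There are simple noetherian domains $A_1$ and $A_2$, each generated over $\kk$ by two elements, with centre $\kk$ and intermediate growth, such that $A_1$ is a principal ideal domain and $A_2$ has infinite Krull dimension in the sense of Gabriel and Rentschler.
\end{theorem}
\begin{proof}
For $A_1$ let $X$ be a single variable and $C=\kk(X)$. For $A_2$ let $X$ and $C$ be as in Nagata's example. In both cases let $R=C(\ww)$ and take $\Lambda$ from Proposition~\ref{Pform}. Rename the countably many variables $\ww$ as $x^{(j)}$, for $x\in X$ and $j\ge1$, and put $x^{(0)}=x$. Then $R$ is a localisation of the polynomial ring over $\kk$ in the $x^{(j)}$, $j\ge0$. Let $\eta$ be the derivation of $R$ with $\eta(x^{(j)})=x^{(j+1)}$. It satisfies
\begin{equation}\label{Ecomm}
\Bigl[\frac{\del}{\del x^{(j+1)}},\eta\Bigr]=\frac{\del}{\del x^{(j)}}.
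\end{equation}

Let $J$ be a nonzero $\eta$-stable ideal of $R$. It is finitely generated, so for each $x$ and all large $j$ the derivation $\del/\del x^{(j)}$ kills its generators, and hence preserves $J$. By \eqref{Ecomm}, all partial derivatives preserve $J$. As $J$ contains a nonzero polynomial and the characteristic is $0$, we get $J=R$. In the same way, an element of $R$ killed by $\eta$ is killed by all partial derivatives, and so lies in $\kk$.

Extend $\eta$ to $\delta$ by Lemma~\ref{Ljacobi}, and let $A=\Lambda[\del;\delta]$. By Proposition~\ref{Pform}, $A$ is a noetherian domain, and it is a principal ideal domain if $C$ is a field. If $I$ is a nonzero ideal of $A$, then $I\cap R$ is $\eta$-stable, and is nonzero by Proposition~\ref{Pideals}(c). So $A$ is simple. By Proposition~\ref{Pideals}(b), its centre is $\ker\eta=\kk$.

The subalgebra generated by $\del$ and $\psi_0$ contains the $\psi_n$ and the elements
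\[ \beta_{mn}=\psi_m\psi_n+\psi_n\psi_m=2B(\psi_m,\psi_n)\in R.\]
By Lemma~\ref{Ljacobi}(a) it contains the $D_n$, so it contains $R$ and equals $A$.

The lower bound of Lemma~\ref{Lgrowth} holds for $A$, with the same proof. For an upper bound, note that the $\beta_{mn}$ commute with each other and with the $\psi_l$, and that $[\del,\beta_{mn}]=\beta_{m+1,n}+\beta_{m,n+1}$. Give $\del$, $\psi_n$, $\beta_{mn}$ the degrees $1$, $n+1$, $m+n+2$. All of the commutation relations are homogeneous, so a word of length $n$ in $\del,\psi_0$ is a linear combination of ordered monomials of degree $n$ in these elements. At most $2k$ of the elements have degree $k$. Thus for $\varepsilon>0$ the growth function satisfies
\[ \log\gamma(n)\le n\varepsilon-\sum_{k\ge1}2k\log(1-e^{-k\varepsilon})=n\varepsilon+\sum_{l\ge1}\frac2l\sum_{k\ge1}ke^{-kl\varepsilon}\le n\varepsilon+\frac{2}{\varepsilon^2}\sum_{l\ge1}\frac1{l^3}.\]
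Taking $\varepsilon=n^{-1/3}$ gives $\log\gamma(n)=O(n^{2/3})$. So $A$ has intermediate growth.

Finally, $A$ is a free right $R$-module, so $J\mapsto AJ$ is a strictly increasing map from ideals of $R$ to left ideals of $A$. Hence the Krull dimension of $A$ is at least that of $R$, which is at least that of $C$. The same argument applies on the other side.
\end{proof}

\subsection{Questions}\label{SSquestions}

Suppose that $\kk$ is uncountable and algebraically closed, as in \cite{PS}. Every maximal ideal of $Z$ then has residue field $\kk$, and the proof of Proposition~\ref{Pfail}(b) shows that no nonzero central quotient of $\Ua(\mf f)$ is noetherian. This agrees with Bell's theorem \cite{Be} that a countably generated noetherian algebra over such a field stays noetherian under all field extensions. An example over $\mathbb C$ would therefore need a different mechanism.

\begin{question}[cf. Corollary~\ref{Cpid}]
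Is there a finitely generated noetherian $\mathbb C$-algebra of intermediate growth? Is there a connected graded one, over any field?
\end{question}

The graded problem goes back to Stephenson and Zhang \cite{SZ}. For the ungraded one, Theorem~\ref{Tfield}(c) suggests a candidate closer to the Virasoro algebra. Let $\mathbb C\{y\}=\mathbb C[y,y',y'',\dots]$, and let $\tau$ be a linear function on $\mathbb C\{y\}$ which kills derivatives. Define a Lie algebra $\Vir_\tau=\mathbb C\{y\}\del\oplus\mathbb Cz$, with $z$ central, by
\[ [f\del,g\del]=(fg'-f'g)\del+\tau(f'g''-f''g')z.\]

\begin{question}[cf. Theorem~\ref{Tfield}(c)]
Suppose that $\tau$ takes algebraically independent values on a basis of $\QQ\{y\}$ modulo derivatives. Is $\Ua(\Vir_\tau)/(z-1)$ noetherian?
\end{question}

\section*{Index of notation}

{\small
\noindent
\begin{tabular}{ll@{\qquad\qquad}ll}
$(a,b)_R$ & Subsection~\ref{SSdiag} & $\mf f$, $Z$, $\Ua_\chi$ & Introduction\\
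$C(\ww)$, $C_j$, $R_j$ & Notation~\ref{Nnagata} & $\gamma(n)$ & Lemma~\ref{Lgrowth}\\
$\Cl(V)$, $\Cl_\chi$, $V_\chi$ & Subsection~\ref{SSbasic} & diagonalisable & Subsection~\ref{SSdiag}\\
$\langle d_0,d_1,\dots\rangle$, $D_n$ & Subsection~\ref{SSdiag} & local & Definition~\ref{Dlocal}
\end{tabular}
}

\begin{thebibliography}{GW2}

\bibitem[Be]{Be} J. P. Bell, \emph{Noetherian algebras over algebraically closed fields}, J. Algebra \textbf{310} (2007), 148--155.

\bibitem[DS]{DS} C. Dean and L. W. Small, \emph{Ring theoretic aspects of the Virasoro algebra}, Comm. Algebra \textbf{18} (1990), 1425--1431.

\bibitem[GH]{GH} R. Gilmer and W. Heinzer, \emph{The Noetherian property for quotient rings of infinite polynomial rings}, Proc. Amer. Math. Soc. \textbf{76} (1979), 1--7.

\bibitem[GW]{GW} K. R. Goodearl and R. B. Warfield, Jr., \emph{An introduction to noncommutative Noetherian rings}, 2nd ed., Cambridge University Press, 2004.

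\bibitem[GW2]{GW2} K. R. Goodearl and R. B. Warfield, Jr., \emph{Krull dimension of differential operator rings}, Proc. London Math. Soc. (3) \textbf{45} (1982), 49--70.

\bibitem[Ha]{Ha} P. Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) \textbf{4} (1954), 419--436.

\bibitem[Ir1]{Ir1} R. S. Irving, \emph{Noetherian algebras and the Nullstellensatz}, in S\'eminaire d'Alg\`ebre Paul Dubreil, Lecture Notes in Math. 740, Springer, 1979.

\bibitem[Ir2]{Ir2} R. S. Irving, \emph{Finitely generated simple Ore domains with big centres}, Bull. London Math. Soc. \textbf{12} (1980), 197--201.

\bibitem[Kn]{Kn} M.-A. Knus, \emph{Quadratic and Hermitian forms over rings}, Springer, 1991.

\bibitem[K\"o]{Ko} G. K\"othe, \emph{Schiefk\"orper unendlichen Ranges \"uber dem Zentrum}, Math. Ann. \textbf{105} (1931), 15--39.

\bibitem[Ma]{Ma} O. Mathieu, \emph{Weakly Noetherian Lie algebra and the Sierra--Walton conjecture}, arXiv:2605.18116.

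\bibitem[MR]{MR} J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian rings}, revised ed., Amer. Math. Soc., 2001.

\bibitem[Na]{Na} M. Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem[PS]{PS} A. V. Petukhov and S. J. Sierra, \emph{The Poisson spectrum of the symmetric algebra of the Virasoro algebra}, Compos. Math. \textbf{159} (2023), 933--984.

\bibitem[PT]{PT} T. A. Pham and H. Tan, \emph{Nonzero central quotients of the Virasoro enveloping algebra are simple}, arXiv:2611.33310.

\bibitem[RS]{RS} R. Resco and L. W. Small, \emph{Affine Noetherian algebras and extensions of the base field}, Bull. London Math. Soc. \textbf{25} (1993), 549--552.

\bibitem[SW]{SW} S. J. Sierra and C. Walton, \emph{The universal enveloping algebra of the Witt algebra is not noetherian}, Adv. Math. \textbf{262} (2014), 239--260.

\bibitem[Sm]{Sm} M. K. Smith, \emph{Universal enveloping algebras with subexponential but not polynomially bounded growth}, Proc. Amer. Math. Soc. \textbf{60} (1976), 22--24.

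\bibitem[SZ]{SZ} D. R. Stephenson and J. J. Zhang, \emph{Growth of graded Noetherian rings}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1593--1605.

\end{thebibliography}

\end{document}
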